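\documentclass[11pt,letterpaper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\PP}{{\cal P}}
\newcommand{\FF}{{\cal F}}
\newcommand{\RR}{{\cal R}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{\large \bf Why interaction over a noisy channel costs
$\sqrt{2\eps}$ if feedback is absent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a binary symmetric channel with small crossover probability $\eps$,
one-way communication loses only $O(\eps\log\frac1\eps)$ of its rate.
Haeupler showed that a conversation in which two parties alternate
single bits can be carried at rate $1-O(\sqrt\eps)$, and conjectured
that this order is optimal. We prove the conjecture, even for schemes
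that decide adaptively who speaks. When the order of speaking is fixed
in advance, we also find the constant: the interactive capacity for
alternating conversations is $1-\sqrt{2\eps}+o(\sqrt\eps)$.

The loss is caused by delay. The converse gives an observer the past
noise and then changes the channel inside a short window, a step resembling
the fixed-delay converse for codes without feedback. The probability
that the parties notice a flip within the window is essentially bounded
by the number of redundant bits they would have sent had there been no
flip. Until they notice, every channel use is wasted. A scheme with
single parity checks and a rarely sent alarm attains the resulting bound.
\end{abstract}

\section{Introduction}

In one-way communication, delay and rate can be treated as separate
concerns. A decoder that waits longer inconveniences its user, but the
encoder goes on sending useful bits in the meantime. A conversation is
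different. What each party says next depends on what it has just heard,
and so everything said between a misunderstanding and its discovery is
useless. Delay is thereby converted into lost rate.

Sahai \cite{Sahai} showed that delay is where feedback makes its value
felt. Near capacity, a code with feedback can spend redundancy after
the channel has misbehaved. A code without feedback has to spend it in
advance, and so needs far more delay for the same reliability. This
paper pursues that theme in a problem not considered in \cite{Sahai},
the {\em interactive capacity} of the binary symmetric channel (BSC).
The outcome is a proof of Haeupler's conjecture \cite{Haeupler} that
this capacity is $1-\Theta(\sqrt\eps)$, along with the exact
coefficient of $\sqrt\eps$ for schemes with a fixed order of speaking.

The rest of this introduction explains informally where the coefficient
comes from. Section~\ref{sec:background} reviews earlier work, and
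Section~\ref{sec:main} gives the definitions and states the results.
The converse is proved in Section~\ref{sec:converse}, which ends by
identifying the step that feedback would break. The matching scheme is
built in Section~\ref{sec:achieve}. Two routine proofs are left to the
Appendix.

\subsection{A simple example using parity checks} \label{sec:example}

Let Alice and Bob run their conversation uncoded, except that after
every $k$ bits Alice sends the parity of those bits as she saw them.
Suppose for now that Bob can report a mismatch for free. If the parties
repeat each chunk that fails its check, then the fraction of channel
uses lost is about $\frac1k+\eps k$, which is at best $2\sqrt\eps$.

The chunk length is not really what a flip should cost. The bits before
the flip are fine, and locating it takes only $O(\log k)$ further bits.
What must be thrown away is the stretch between the flip and its
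detection, and this has average length $\frac k2$. The loss becomes
\begin{equation} \label{eqn:tradeoff}
\frac1k+\frac{\eps k}{2},
\end{equation}
whose minimum is $\sqrt{2\eps}$, attained at $k=\sqrt{2/\eps}$.

With noiseless feedback, the speaker sees the flip as it happens. No
checks are needed, since the speaker can interrupt with a reserved
string of $O(\log\frac1\eps)$ bits. The loss is then only
$O(\eps\log\frac1\eps)$.

This accounting only concerns particular schemes. A general scheme need
not have chunks or identifiable check bits. It could spread its
redundancy thinly, pursue several continuations of the conversation at
once, or vary who speaks. The work in the converse lies in showing that
none of this removes the square root.

\section{Background} \label{sec:background}

\subsection{Delay and feedback in one-way communication}

Pinsker \cite{Pinsker} showed for the BSC that the sphere-packing bound
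limits reliability at a fixed delay when there is no feedback. Sahai
\cite{Sahai} gave a version for general channels and showed that the
conclusion is false with feedback. The exponent then generically
vanishes linearly at capacity instead of quadratically.

Two of his methods have analogues here. The converse without feedback in
\cite{Sahai} first feeds the past errors forward to the decoder. The
past then becomes harmless, and the channel needs to be altered only
over a window as long as the delay. We feed the past noise forward to
an observer of the conversation and alter a single noise symbol at the
start of a window. The codes with feedback in \cite{Sahai} separate the
data from a low-rate stream of ``punctuation'' that handles flow
control. Our alarm plays a similar role. No theorem of \cite{Sahai} is needed
as a black box.

\subsection{Interactive coding}

Schulman \cite{Schulman92,Schulman96} proved that any conversation can
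be carried over the BSC at a positive rate. Kol and Raz \cite{KolRaz}
began the study of rates near one. Writing $h$ for the binary entropy
function, they achieved $1-O(\sqrt{h(\eps)})$ for alternating
conversations. They also proved an upper bound of
$1-\Omega(\sqrt{h(\eps)})$ for schemes with a fixed order of speaking.
Their hard instance is a pointer-following problem whose messages are
many bits long.

Haeupler \cite{Haeupler} then achieved $1-O(\sqrt\eps)$, which exceeds
that upper bound. There is no contradiction, because his scheme either
starts from a regular order of speaking, such as alternation, or
chooses the speaker adaptively as in \cite{GHS}. On the strength of a
tradeoff like (\ref{eqn:tradeoff}), he conjectured that
$1-\Theta(\sqrt\eps)$ is optimal for random errors. The survey
\cite{Gelles} discusses the question. As far as we know, the best upper
bound in either of his settings has been the one-way capacity
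$1-h(\eps)$.

Several nearby problems have a much smaller loss. Gelles and Haeupler
\cite{GellesHaeupler} achieve $1-O(h(\eps))$ for alternating
conversations if there is noiseless feedback or if the errors are
erasures. Haeupler and Velingker \cite{HaeuplerVelingker} achieve the
same order when the average message is long enough. In other
directions, \cite{BKOS} bounds the interactive capacity from below at
all noise levels, and \cite{EKPS} shows that arbitrary orders of
speaking over large alphabets can keep the rate away from one.

From communication complexity we borrow the cut-and-paste property of
the Hellinger affinity and its relation to information, as used by
Bar-Yossef, Jayram, Kumar and Sivakumar \cite{BJKS}. The relation rests
on the inequality \cite{Lin}
\begin{equation} \label{eqn:lin}
h(p)\le 2\sqrt{p(1-p)},\qquad 0\le p\le1.
\end{equation}
All logarithms and entropies in this paper are to base $2$.

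\section{Main results and examples} \label{sec:main}

\begin{definition} \label{def:conversation}
An {\em alternating conversation of length $n$} assigns a label
$e_v\in\{0,1\}$ to each binary string $v$ of length $|v|<n$. These
strings are the {\em nodes} of a binary tree, and $|v|$ is the {\em
depth} of $v$. Alice owns the nodes of even depth and her input $x$ is
the list of their labels. Bob owns the nodes of odd depth and his input
$y$ is the list of their labels. The {\em path} is defined by
$\pi_0=\emptyset$ and $\pi_{j+1}=\pi_je_{\pi_j}$. The nodes
$\pi_0,\ldots,\pi_{n-1}$ are {\em on-path}, and all other nodes are
{\em off-path}.
\end{definition}

Every noiseless protocol that alternates single bits has this form. The
label $e_v$ is what the owner of $v$ would say after the history $v$.

\begin{definition} \label{def:simulation}
An {\em $N$-round simulation} over the BSC with crossover probability
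$\eps$ operates as follows. In each round, each party either transmits
a bit or listens. Its action may depend on its input, on what it has
heard, and on private and shared randomness.
\begin{itemize}
\item If exactly one party transmits, the other hears the bit flipped
  with probability $\eps$, independently of everything else.
\item A transmitting party hears nothing.
\item If both listen, they hear independent fair bits.
\end{itemize}
The simulation is {\em scheduled} if each round has exactly one
transmitter, fixed in advance. An {\em error} occurs unless both
parties output $\pi_n$ at the end.
\end{definition}

In the adaptive model of \cite{GHS,Haeupler}, an adversary chooses what
two listeners hear. Fair bits are one possible choice, and so our
converse applies to that model too.

\begin{definition}
A rate $R$ is {\em achievable} if there are $N(n)$-round simulations
with $\liminf_{n\to\infty} n/N(n)\ge R$ whose probability of error,
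maximized over the inputs, tends to zero. The supremum of achievable
rates is $C_a(\eps)$. The supremum for scheduled simulations is
$C_s(\eps)\le C_a(\eps)$.
\end{definition}

\subsection{Main results}

\begin{theorem} \label{thm:converse}
For every $0<c<\sqrt2$ there is an $\eps_0>0$ such that the following
holds for $0<\eps<\eps_0$ and $n\ge1/\eps$. If an $N$-round simulation
has error probability at most $\eps$ when the labels are iid fair bits,
then
\[
N\ge\left(1+\tfrac c2\sqrt\eps\right)n.
\]
If the simulation is scheduled, then $N\ge(1+c\sqrt\eps)\,n$.
\end{theorem}

\begin{theorem} \label{thm:achieve}
As $\eps\to0$,
$C_s(\eps)\ge1-\sqrt{2\eps}-O(\eps^{2/3}\log^2\frac1\eps)$.
\end{theorem}

Together, these give the capacity.

\begin{corollary} \label{cor:capacity}
As $\eps\to0$,
\[
1-C_s(\eps)=(1+o(1))\sqrt{2\eps},\qquad
\left(\tfrac12-o(1)\right)\sqrt{2\eps}\le1-C_a(\eps)\le(1+o(1))\sqrt{2\eps}.
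\]
\end{corollary}

This proves Haeupler's conjecture for random errors. It covers his
oblivious errors as well: a simulation that succeeds with high
probability against every fixed pattern of at most $\eps N$ flips also
does so over a BSC with crossover probability $\eps/2$. Comparing with
\cite{GellesHaeupler} shows that for all small $\eps$, feedback
strictly increases the interactive capacity, although it leaves the
one-way capacity unchanged.

\subsection{Numerical examples}

Table~\ref{tab:numbers} compares the one-way loss with the leading term
of the interactive loss. The ratio between them grows without bound as
the channel improves.

\begin{table}[htbp]
\caption{The one-way loss, the leading term of $1-C_s(\eps)$, and the
best spacing of parity checks.}
\label{tab:numbers}
\centering
\begin{tabular}{c|c|c|c}
$\eps$ & $h(\eps)$ & $\sqrt{2\eps}$ & $\sqrt{2/\eps}$\\ \hline
$10^{-4}$ & $1.5\times10^{-3}$ & $1.4\times10^{-2}$ & $141$\\
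$10^{-6}$ & $2.1\times10^{-5}$ & $1.4\times10^{-3}$ & $1414$\\
$10^{-8}$ & $2.8\times10^{-7}$ & $1.4\times10^{-4}$ & $14142$
\end{tabular}
\end{table}

\section{Upper-bounding the interactive capacity without feedback}
\label{sec:converse}

To prove Theorem~\ref{thm:converse}, we first show that the
transmissions in excess of $n$ must pay both for redundancy and for the
off-path labels that get disclosed. A small excess then forces the
simulation to walk down the tree one node per round. Finally, we show
that after a flip the parties keep walking, now off the path, unless
they have paid for enough redundancy.

Fix $\kappa\in(0,\frac12)$ so that $(1-h(\kappa))\sqrt2>c$. In this
section, $O(\cdot)$ and $o(\cdot)$ refer to $\eps\to0$ with $c$ and
$\kappa$ fixed. They are uniform in $n\ge1/\eps$ and in the simulation.
The labels are iid fair bits. By averaging, the private and shared
randomness can be fixed so that the error probability is still at most
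$\eps$. The parties are therefore taken to be deterministic.

Let $S$ be the expected total number of transmissions by the two
parties. A scheduled simulation has $S=N$. In general, rounds with two
transmitters can make $S$ larger, but not by much.

\begin{lemma} \label{lem:collisions}
$S\le2N-n+nh(\eps)$.
\end{lemma}
{\em Proof:} See Appendix~\ref{app:collisions}.

Consequently, a simulation that violates either claim of the theorem
satisfies
\begin{equation} \label{eqn:assume}
N\le(1+c\sqrt\eps)\,n,\qquad S\le(1+c\sqrt\eps+h(\eps))\,n.
\end{equation}
We assume (\ref{eqn:assume}) and derive a contradiction for small
$\eps$.

\subsection{An observer with feedforward of the noise}

Let $X_t$ be the bit that Alice transmits in round $t$, or a fresh fair
{\em filler} bit if she listens. Define $Y_t$ in the same way for Bob.
Let $Z_t$ be iid with $\PP(Z_t=1)=\eps$. If Bob listens he hears
$X_t\oplus Z_t$, and if Alice listens she hears $Y_t\oplus Z_t$. This
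realizes the channel of Definition~\ref{def:simulation} exactly. The
{\em records} of the two parties are
\[
A_t=(X_t,\,Y_t\oplus Z_t),\qquad B_t=(X_t\oplus Z_t,\,Y_t).
\]
A record may contain more than its party has heard. What matters is
that each party's actions and output are functions of its own input and
its own record. Our observer knows the noise as well as the signals:
\[
\FF_t=\sigma(X_1^t,Y_1^t,Z_1^t)=\sigma(A_1^t,B_1^t).
\]

For a record $a$ and a binary sequence $z$ of the same length, let
$a\oplus z$ be $a$ with both coordinates flipped in each round where
$z$ is $1$. Multiplying the conditional probabilities round by round
gives
\begin{equation} \label{eqn:product}
\PP(x,\,y,\,A_1^t=a\mid Z_1^t=z)=f(x,a)\,g(y,a\oplus z).
\end{equation}
Here $f(x,a)$ is the prior probability of $x$ times the product, over
$i\le t$, of the probability that $X_i$ equals the first coordinate of
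$a_i$ when Alice has input $x$ and record $a_1^{i-1}$. The function $g$
is defined in the same way from Bob's bits. Neither function depends on
$z$. Also, $f$ does not involve the second coordinate of $a_t$, and $g$
does not involve the first coordinate of Bob's last entry.

Let $L_j$ be the collection of all labels at depths less than $j$. For
each node $v$, define
\[
p_t(v)=\PP(e_v=1\mid\FF_t,L_{|v|}).
\]

\begin{lemma} \label{lem:local}
(a) Given $\FF_t$, the inputs $x$ and $y$ are independent. Given
$\FF_{t-1}$, the pairs $(x,X_t)$ and $(y,Y_t)$ are independent.

(b) If Alice owns $v$, then $p_t(v)$ is a fixed function of
$A_1^{t-1}$, $X_t$ and her own labels at depths less than $|v|$. It is
unchanged by conditioning additionally on $y$. The symmetric statement
holds for Bob.
\end{lemma}
{\em Proof:} The first claim of (a) is the product form
(\ref{eqn:product}). The second follows because, given $\FF_{t-1}$, the
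bit $X_t$ is generated from $x$ and one fresh filler, and $Y_t$ from $y$
and another. For (b), the conditional law of $x$ given $(\FF_t,y)$ is
proportional to $f(\cdot,A_1^t)$. \hfill $\Diamond$

\begin{definition}
A node $v$ is {\em revealed} by its owner in the first round $T_v\le N$
for which $p_{T_v}(v)\notin(\kappa,1-\kappa)$. If there is no such
round, then $T_v=\infty$.
\end{definition}

By Lemma~\ref{lem:local}(b), a party's input and record determine which
nodes it reveals and when. They do not determine whether those nodes
are on-path.

\subsection{Accounting for the transmissions}

Let $W$ be the expected number of off-path nodes that are revealed. Let
the {\em redundancy} $\rho_t\ge0$ be $2$ minus the entropy of the
conditional law of $(X_t,Y_t)$ given $\FF_{t-1}$. This is an
$\FF_{t-1}$-measurable random variable. Put $\RR=\sum_{t=1}^NE[\rho_t]$.

\begin{lemma} \label{lem:budget}
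The expected number of on-path nodes that are never revealed is at most
$nh(\eps)/h(\kappa)$, and
\[
(1-h(\kappa))\,W+\RR\le S-n+nh(\eps).
\]
\end{lemma}
{\em Proof:} The entropy $H(X_t,Y_t\mid x,y,\FF_{t-1})$ is the expected
number of listeners in round $t$. The noise $Z_t$ is independent of
$(x,y,\FF_{t-1},X_t,Y_t)$. The chain rule over rounds therefore gives
$I(x,y;\FF_N)=S-\RR$. Since the labels are independent, the chain rule
over depths gives
\begin{equation} \label{eqn:depths}
S-\RR\ge\sum_vI(e_v;\FF_N\mid L_{|v|})=E\sum_v\big[1-h(p_N(v))\big].
\end{equation}

Consider the on-path terms. The node $\pi_j$ is determined by $L_j$. If
$j$ is even, then Lemma~\ref{lem:local}(b) and Fano's inequality for
Bob's output give
\[
E[h(p_N(\pi_j))]=H(e_{\pi_j}\mid\FF_N,L_j,y)\le h(\eps).
\]
Odd $j$ is symmetric. So the on-path terms contribute at least
$n-nh(\eps)$ to (\ref{eqn:depths}). A node that is never revealed has
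$h(p_N(v))>h(\kappa)$, and so Markov's inequality gives the first claim.

For the off-path terms, $1-h(p_t(v))$ is a nonnegative submartingale in
the filtration generated by $(\FF_t,L_{|v|})$. The event that $v$ is
off-path and $T_v=t$ belongs to this filtration at time $t$. On that
event, the submartingale is at least $1-h(\kappa)$ at time $t$. Summing
over $v$ and $t$, the off-path terms contribute at least
$(1-h(\kappa))W$. \hfill $\Diamond$

Since $h(\eps)=o(\sqrt\eps)$, Lemma~\ref{lem:budget} and
(\ref{eqn:assume}) imply
\begin{equation} \label{eqn:upper}
(1-h(\kappa))(W+\RR)\le(c+o(1))\sqrt\eps\,n.
\end{equation}

\subsection{Efficient simulations advance one node per round}

A party that runs ahead of the other is guessing, and so it often
reveals off-path nodes. For a revealed node $v$, let $U(v)$ be the
number of ancestors $u$ of $v$ that belong to the other party and have
$T_u\ge T_v$.

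\begin{lemma} \label{lem:ahead}
The expected number of revealed on-path nodes with $U(v)\ge1$ is at
most $W/\kappa$. For any integer $\ell\ge1$, the expected number with
$U(v)\ge\ell$ is at most $(1-\kappa)^\ell(n+W)$.
\end{lemma}
{\em Proof:} Fix a node $v$, say one of Alice's, and a round $t$.
Condition on a value of $(\FF_{t-1},x,X_t)$ for which $T_v=t$. By
Lemma~\ref{lem:local}(a), the law of $y$ is still its law given
$\FF_{t-1}$.

Expose $y$ one depth at a time. When the depth of one of Bob's
ancestors $u$ of $v$ is reached, it is already determined whether
$T_u\ge t$. If so, then $e_u$ equals $1$ with conditional probability
$p_{t-1}(u)\in(\kappa,1-\kappa)$. It thus points away from $v$ with
conditional probability at least $\kappa$, which makes $v$ off-path.
Applying this to the first such ancestor, and then to the first $\ell$
of them, gives the conditional bounds
\[
\PP(v\text{ off-path})\ge\kappa\,\PP(U(v)\ge1),\qquad
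\PP(v\text{ on-path},\ U(v)\ge\ell)\le(1-\kappa)^\ell.
\]
Average over the conditioning and sum over $v$ and $t$. The expected
total number of revealed nodes is at most $n+W$. \hfill $\Diamond$

Call a node {\em timely} if it is on-path, is revealed, and is revealed
strictly after all its proper ancestors. Any other revealed node is
{\em stray}. Timely nodes are revealed in distinct rounds and in order
of depth. Call round $t$ {\em clean} if exactly one node is revealed in
it and that node is timely. This node is then denoted by $v_t$.

If $\pi_j$ and $\pi_{j-1}$ are both revealed with $U=0$, then $\pi_j$ is
timely. Indeed, the ancestors of opposite parity precede $\pi_j$, while
those of the same parity precede $\pi_{j-1}$, which precedes $\pi_j$.
The root is timely whenever it is revealed. So by
Lemmas~\ref{lem:budget} and \ref{lem:ahead}, the expected number of
on-path nodes that are not timely is at most
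$2W/\kappa+2nh(\eps)/h(\kappa)$. The number of clean rounds is at least
the number of timely nodes minus the number of stray nodes. Using
(\ref{eqn:assume}) and (\ref{eqn:upper}), we get $N=(1+o(1))n$ and
\begin{equation} \label{eqn:few}
E\big[\#\{\text{on-path nodes not timely}\}+\#\{\text{stray nodes}\}
+\#\{\text{rounds not clean}\}\big]=O(\sqrt\eps\,n).
\end{equation}

Now choose a window length $k$ and a tolerance $\ell$:
\begin{equation} \label{eqn:k}
k=2\left\lceil\frac1{\sqrt{2\eps}}\right\rceil,\qquad
\ell=\lceil\sqrt k\,\rceil.
\end{equation}
From here on, $t$ ranges over $1,\ldots,N-k$ and $s$ ranges over the
even integers in $[12\ell,k]$. Say that $(t,s)$ is {\em regular} if the
following hold.
\begin{enumerate}
\item[(R1)] Rounds $t$, $t+1$, $t+s-1$ and $t+s$ are clean. The node
  $v_{t+1}$ is a child of $v_t$, and $v_{t+s}$ is a child of
  $v_{t+s-1}$.
\item[(R2)] Among rounds $t,\ldots,t+k$, at most $\ell$ are not clean,
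  and at most $\ell$ stray nodes are revealed.
\item[(R3)] At most $\ell$ of the on-path nodes at depths
  $|v_t|+1,\ldots,|v_t|+k$ are not timely.
\end{enumerate}

\begin{lemma} \label{lem:regular}
Uniformly in $s$, $\sum_t\PP((t,s)\text{ is not regular})=O(n/\ell)$.
\end{lemma}
{\em Proof:} Suppose that rounds $i$ and $i+1$ are clean but $v_{i+1}$
is not a child of $v_i$. Then the on-path child of $v_i$ is not timely,
because there is no round between $i$ and $i+1$ in which to reveal it.
Different $i$ give different such children. So by (\ref{eqn:few}), the
expected number of $t$ violating (R1) is $O(\sqrt\eps\,n)$.

Each object counted in (\ref{eqn:few}) is counted in (R2) or (R3) for
at most $k+1$ values of $t$. For (R3), this is because different clean
rounds have different depths $|v_t|$. By Markov's inequality, the
expected number of remaining violations is
$O(k\sqrt\eps\,n/\ell)=O(n/\ell)$. \hfill $\Diamond$

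\subsection{Changing the channel inside a window}

Fix $(t,s)$. For $z\in\{0,1\}$, let $\PP_z$ be the law of the system
conditioned on
\[
Z_t=z,\qquad Z_{t+1}=\cdots=Z_{t+s}=0,
\]
and let $E_z$ be the corresponding expectation. The next lemma is the
heart of the argument. Behavior that is typical for each party without
the flip persists with the flip, except to the extent that the {\em
noiseless} window contains redundancy.

\begin{lemma} \label{lem:unnoticed}
Let the event $G_A$ be determined by $(x,A_1^{t+s})$ and the event $G_B$
by $(y,B_1^{t+s})$. If $\PP_0(G_A\cap G_B)\ge1-\gamma$, then
\[
\PP_1(G_A\cap G_B)\ge1-2\sqrt\gamma-\sum_{i=t}^{t+s}E_0[\rho_i].
\]
\end{lemma}
{\em Proof:} The past $\FF_{t-1}$ has the same law under $\PP_0$ and
$\PP_1$. Since the square root is concave, it suffices to prove the
bound conditionally on each value of this past.

Let $a$ range over the $2^{2(s+1)}$ values of $A_t^{t+s}$, and let $a'$
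be $a$ with both coordinates flipped in round $t$. Bob's record in the
window is $a$ under $\PP_0$ and $a'$ under $\PP_1$. Sum the first factor
of (\ref{eqn:product}) over the $x$ for which $G_A$ holds, and the
second over the $y$ for which $G_B$ holds. This gives nonnegative
functions $\bar f$ and $\bar g$ with
\[
\PP_0(A_t^{t+s}=a,\ G_A\cap G_B)=\bar f(a)\bar g(a),\qquad
\PP_1(A_t^{t+s}=a,\ G_A\cap G_B)=\bar f(a)\bar g(a').
\]
Put $Q(a)=\PP_0(A_t^{t+s}=a)$ and $\bar Q(a)=\bar f(a)\bar g(a)\le Q(a)$.
Since $a\mapsto a'$ is an involution, the inequality of arithmetic and
geometric means gives
\[
\PP_1(G_A\cap G_B)
=\sum_a\frac{\bar f(a)\bar g(a')+\bar f(a')\bar g(a)}2
\ge\sum_a\sqrt{\bar Q(a)\bar Q(a')}.
\]
The vectors $\sqrt Q$ and $\sqrt{\bar Q}$ have Euclidean norm at most
one, and their squared distance is at most
$\sum_a(Q(a)-\bar Q(a))\le\gamma$. Two applications of the
Cauchy--Schwarz inequality give
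\begin{equation} \label{eqn:affinity}
\PP_1(G_A\cap G_B)\ge\sum_a\sqrt{Q(a)Q(a')}-2\sqrt\gamma.
\end{equation}

To bound this sum, describe $a$ by first giving the unordered pair
$\{a,a'\}$ and then saying which member it is. By (\ref{eqn:lin}),
\begin{align*}
H(Q)&\le2(s+1)-1+\sum_{\{a,a'\}}\big(Q(a)+Q(a')\big)\,
h\!\left(\frac{Q(a)}{Q(a)+Q(a')}\right)\\
&\le2(s+1)-1+\sum_a\sqrt{Q(a)Q(a')}.
\end{align*}
Under $\PP_0$ we have $A_i=(X_i,Y_i)$ throughout the window.
Conditioning on the noise of rounds $i$ and later does not change the
law of $(X_i,Y_i)$ given $\FF_{i-1}$. So the chain rule gives
$2(s+1)-H(Q)=\sum_{i=t}^{t+s}E_0[\rho_i]$. Substituting into
(\ref{eqn:affinity}) finishes the proof. \hfill $\Diamond$

Let $\gamma_{t,s}=\PP_0((t,s)\text{ is not regular})$. A noiseless
window has probability $(1-\eps)^{s+1}=1-o(1)$. Lemma~\ref{lem:regular}
and the Cauchy--Schwarz inequality therefore give, uniformly in $s$,
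\begin{equation} \label{eqn:gamma}
\sum_t\sqrt{\gamma_{t,s}}=O(n/\sqrt\ell)=o(n).
\end{equation}
Next, we check that the flip does send the listener the wrong way.

\begin{lemma} \label{lem:wrongturn}
Under $\PP_1$, the following all hold with probability at least
$1-(1+\kappa^{-1})\gamma_{t,s}$.
\begin{enumerate}
\item[(i)] Round $t$ is clean.
\item[(ii)] At most $\ell$ of the on-path nodes at depths
  $|v_t|+1,\ldots,|v_t|+k$ have been revealed by round $t$.
\item[(iii)] The off-path child of $v_t$ is revealed in round $t+1$.
\end{enumerate}
\end{lemma}
{\em Proof:} By Lemma~\ref{lem:local}(b), the event that (i) and (ii)
hold is determined by $(x,y,\FF_{t-1},X_t,Y_t)$. It thus has the same
probability under $\PP_1$ as under $\PP_0$. Regularity implies this
event, since the nodes counted in (ii) are not timely. So it fails with
probability at most $\gamma_{t,s}$.

For (iii), let $J$ be the least $j<n$ with $T_{\pi_j}\ge t$, if there is
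one. When round $t$ is clean, $v_t=\pi_J$. Let $V_0$ be the event that
$J$ exists and the party not owning $\pi_J$ reveals exactly one node in
round $t+1$, namely the on-path child of $\pi_J$. Define $V_1$ in the
same way with the off-path child. Regularity implies $V_0$, and so it is
enough to show
\begin{equation} \label{eqn:swap}
\PP_1(V_1^c)\le\kappa^{-1}\PP_0(V_0^c).
\end{equation}

The law of $J$ is the same under $\PP_0$ and $\PP_1$. If $J$ does not
exist or equals $n-1$, both events fail. Otherwise consider $J=j$, with
$j$ even by symmetry. This event is determined by $(\FF_{t-1},L_j)$.
Condition on $\FF_{t-1}$, $L_j$, $y$, and Bob's potential filler bits
for rounds $t$ and $t+1$. The joint law of these variables with
$(x,X_t)$ is the same under $\PP_0$ and $\PP_1$. Under $\PP_z$, the set
of nodes Bob reveals in round $t+1$ is now $\Sigma(X_t\oplus z)$ for a
fixed function $\Sigma$. Each child of $\pi_j$ is on-path with
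conditional probability at least $\kappa$, because
$p_{t-1}(\pi_j)\in(\kappa,1-\kappa)$.

If $\Sigma(0)$ and $\Sigma(1)$ are $\{\pi_j0\}$ and $\{\pi_j1\}$ in some
order, then $V_1$ occurs with the flip exactly when $V_0$ occurs without
it. If they are not, one of these two singletons is never produced, and
$V_0$ fails with conditional probability at least $\kappa$. In both
cases the conditional form of (\ref{eqn:swap}) holds. \hfill $\Diamond$

\subsection{Adding up the losses}

Call a revealed node {\em wasted} if it is off-path or has
$U(v)\ge\ell$. Since $\ell$ is of order $\eps^{-1/4}$,
Lemma~\ref{lem:ahead} shows that
\begin{equation} \label{eqn:wasted}
E[\#\{\text{wasted nodes}\}]\le W+o(\sqrt\eps\,n).
\end{equation}

Let $G_A$ be the event that Alice behaves as follows.
\begin{itemize}
\item She reveals exactly one node $w_A$ in rounds $\{t,t+1\}$, and
  exactly one node $u_A$ in rounds $\{t+s-1,t+s\}$.
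\item The node $u_A$ is a descendant of $w_A$, and
  $|u_A|\ge|w_A|+8\ell$.
\item At most $\ell$ of the nodes she reveals in rounds $t,\ldots,t+s$
  lie outside the subtree rooted at $w_A$.
\end{itemize}
Define $G_B$, $w_B$ and $u_B$ in the same way for Bob. These events make
no reference to the path. By Lemma~\ref{lem:local}(b), they are of the
kind required in Lemma~\ref{lem:unnoticed}.

Regularity implies both events. The first item follows from (R1), since
a node and its child have different owners. The second holds because at
least $s-2-\ell\ge8\ell$ of the rounds $t+2,\ldots,t+s-1$ are clean and
timely nodes appear in order of depth. The third holds because only
stray nodes can lie outside the subtree. Hence
$\PP_0(G_A\cap G_B)\ge1-\gamma_{t,s}$.

Now suppose that $G_A$, $G_B$ and (i)--(iii) of
Lemma~\ref{lem:wrongturn} all hold. We claim that $u_A$ and $u_B$ are
both wasted. By symmetry, let Alice own $v_t$. Then $w_A=v_t$, and $w_B$
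is the off-path child of $v_t$. Its descendant $u_B$ is off-path too.

If $u_A$ is off-path there is nothing more to prove. If it is on-path,
its ancestors include Bob's $4\ell$ on-path nodes at depths
$|v_t|+1,|v_t|+3,\ldots,|v_t|+8\ell-1$. By (ii), at most $\ell$ of these
were revealed by round $t$. They lie outside the subtree of $w_B$, and
so by $G_B$ at most $\ell$ more are revealed by round $t+s$. Thus
$U(u_A)\ge2\ell$, which proves the claim.

Lemmas~\ref{lem:unnoticed} and \ref{lem:wrongturn} now show that under
$\PP_1$, two wasted nodes are revealed in rounds $\{t+s-1,t+s\}$ with
probability at least
\begin{equation} \label{eqn:perpair}
1-(3+\kappa^{-1})\sqrt{\gamma_{t,s}}
-(1-\eps)^{-(s+1)}\sum_{i=t}^{t+s}E[\rho_i].
\end{equation}
The last term uses $\rho_i\ge0$ to pass from $E_0$ to $E$.

The noise pattern defining $\PP_1$ has probability $\eps(1-\eps)^s$. In
any one run, the pairs of rounds $\{t+s-1,t+s\}$ whose patterns occur
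are disjoint. This is because $t$ must be the most recent flip and $s$
is even. So no wasted node is counted twice when we sum over $(t,s)$.
Combining (\ref{eqn:gamma}), (\ref{eqn:wasted}) and (\ref{eqn:perpair})
with $N-k=(1+o(1))n$ gives
\begin{align*}
W+o(\sqrt\eps\,n)
&\ge\sum_s2\eps\Big[(1-o(1))\,n-(1+o(1))(s+1)\RR\Big]\\
&\ge(1-o(1))\,\eps kn-(1+o(1))\,\frac{\eps k^2}2\,\RR.
\end{align*}
The second line holds because $s$ takes $(1-o(1))k/2$ values and
$\sum_s(s+1)\le(1+o(1))k^2/4$. By (\ref{eqn:k}), $\eps k\ge\sqrt{2\eps}$
and $\eps k^2/2\to1$. Since $\RR=O(\sqrt\eps\,n)$, it follows that
\[
W+\RR\ge(\sqrt2-o(1))\sqrt\eps\,n.
\]
As $(1-h(\kappa))\sqrt2>c$, this contradicts (\ref{eqn:upper}) for all
small enough $\eps$. Theorem~\ref{thm:converse} follows. \hfill $\Box$

\subsection{Comments}

The conclusion fails with feedback \cite{GellesHaeupler}, and the step
that breaks is Lemma~\ref{lem:unnoticed}. With feedback the transmitter
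sees $Z_t$, so the factors in (\ref{eqn:product}) are no longer the same
functions with and without the flip. Redundancy can then be confined to
the rare runs in which a flip has just happened, where it adds little
to $\RR$. On an erasure channel, the listener has this knowledge
instead.

Frequent alternation is needed too. It is what makes a single flip send
both parties off the path almost at once. With long messages there is
time to correct a flip before anyone has to act on it, which is
consistent with \cite{HaeuplerVelingker}.

The factor of two between the claims of Theorem~\ref{thm:converse}
arises only in Lemma~\ref{lem:collisions}. When both parties transmit,
our observer is credited with two bits that neither party hears.

\section{Achievability with a fixed order of speaking}
\label{sec:achieve}

To prove Theorem~\ref{thm:achieve}, two gaps in the example of
Section~\ref{sec:example} must be filled. Bob cannot be given a slot to
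acknowledge each check, since that would double the first term of
(\ref{eqn:tradeoff}). He instead raises an alarm by putting a reserved
string in his data slots, a device also used in \cite{GellesHaeupler}.
Multiple flips must also be handled, but they are rare enough to be
left to a coarser layer of checks.

Throughout, $\eps$ is small and the tree is extended below depth $n$
with zero labels. Each party holds a current node. It only moves down
from one of its own nodes by following that node's label. Consequently,
{\em whenever the two parties hold the same node, it is on-path}.

\subsection{The scheme for one frame}

Take $k$ as in (\ref{eqn:k}), $m=\lceil\eps^{-1/6}\rceil$ and
$\lambda=\lceil\log\frac1\eps\rceil$. Then $4\lambda\le k$ and
$k+1<2^\lambda$. A {\em chunk} consists of $k$ data slots, alternating
between Alice and Bob, followed by one check slot for Alice. A {\em
frame} consists of $m$ chunks and a {\em tail} of $4\lambda$ alternating
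slots. The tail carries zeros unless it is needed for a repair. The
frame length is
\[
M=m(k+1)+4\lambda=\Theta(\eps^{-2/3}).
\]
Each chunk after the first, and also the tail, has its own {\em alarm
string} of $\lambda$ fresh shared random bits. The rules are as follows.
\begin{enumerate}
\item In a data slot, each party checks whether the scheduled speaker
  owns the node that it holds. If so, the speaker sends the label and
  follows it, while the listener follows the bit it hears. If not, the
  party treats the slot as idle and stays put, sending $0$ if it is the
  speaker.

\item In the check slot, Alice sends the parity of the $k$ bits that
  she sent or heard in the chunk. Bob compares it with his own parity.

\item After his first mismatch in a frame, Bob uses his first $\lambda$
  slots of the next chunk (or the tail) to send its alarm string. Alice
  recognizes an alarm the first time in a frame that she hears the
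  alarm string in these slots.

\item A party that has sent or recognized an alarm computes its {\em
  syndrome}. This is the XOR of the $\lambda$-bit expansions of those
  positions in $\{1,\ldots,k+1\}$ of the preceding chunk at which it
  sent or heard a $1$. The syndromes are exchanged in slots
  $2\lambda+1,\ldots,4\lambda$.

\item The party reads the XOR of the two syndromes as a position in the
  preceding chunk. It returns to the node that it held just before that
  slot, or stays put if the position is invalid. It then resumes rule 1
  for the remaining data slots of the frame.
\end{enumerate}

\subsection{Analysis of the rate}

Suppose the parties start a frame at the same node. Call the frame {\em
good} if it has at most one flip, no flip in the tail, and no alarm
recognized by Alice that Bob did not send. When Bob is not sending an
alarm string, what Alice hears in those slots is independent of it. So
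a frame fails to be good with probability at most
\[
(\eps M)^2+4\lambda\eps+m2^{-\lambda}=O(\eps^{2/3}).
\]

In a good frame with no flip, the parties stay together and at most one
data slot is idle. Now suppose there is a flip at position $i$ of some
chunk. The two versions of that chunk differ only at position $i$, so
Bob sees a mismatch. The alarm and the syndromes arrive intact, and the
XOR of the syndromes is $i$. Both parties return to the common node they
held before the flip. This loses $k+1-i$ data slots in that chunk, at
most $4\lambda$ for the repair, and at most one further idle slot.

Define the {\em credit} of a frame to be the depth gained if it is good,
and zero otherwise. Each slot is flipped with probability $\eps$. So
whatever the inputs and the past, the expected credit is at least
\begin{align}
\mu&=mk-2-\eps m\sum_{i=1}^{k+1}(k+1-i+4\lambda)-O(\eps^{2/3})\,mk
\nonumber\\
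&\ge M\left(1-\frac1{k+1}-\frac{\eps k}2-O(\lambda\eps^{2/3})\right)
=M\left(1-\sqrt{2\eps}-O(\lambda\eps^{2/3})\right). \label{eqn:mu}
\end{align}

\subsection{Driving the probability of error to zero}

An {\em agreement test} with parameter $\delta$ works as follows. The
parties apply a fresh shared random function with
$\lceil\log\frac2\delta\rceil$ output bits to their nodes. They exchange
the results, repeating each bit $O(\log\frac1\delta)$ times and decoding
by majority. This takes $O(\log^2\frac1\delta)$ scheduled rounds. Except
with probability $\delta$, both parties learn correctly whether their
nodes are equal.

Run $F=\lceil\eps^{-3}\rceil$ frames, following each by a test with
$\delta=\eps^8$. A party that finds disagreement returns to the node it
held at the start of the frame. With probability at least $1-F\eps^8$,
this system behaves like one with perfect tests. In that system, every
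frame starts at a common on-path node and the total depth gained is at
least the sum of the credits. Each credit lies in $[0,M]$. By Azuma's
inequality, their sum is at least $F(\mu-\eps M)$ except with
probability $\exp(-F\eps^2/2)$.

Let $n_0$ be the largest even integer not exceeding $F(\mu-\eps M)$, and
have each party output the first $n_0$ bits of its node, padded if
necessary. This is a scheduled simulation with
$N_0=F(M+O(\lambda^2))$ rounds and error probability at most $\eps^4$.
By (\ref{eqn:mu}),
\[
n_0\ge\eps^{-3},\qquad
\frac{n_0}{N_0}\ge1-\sqrt{2\eps}-O(\lambda^2\eps^{2/3}).
\]

The last step is the recursive rewinding used in
\cite{Schulman92,KolRaz,BKOS}.

\begin{lemma} \label{lem:recursion}
Suppose that a scheduled $N_0$-round simulation for an even length
$n_0\ge\eps^{-3}$ has error probability at most $\eps^4$ on every input,
and that $N_0\ge n_0$. Then $C_s(\eps)\ge(1-O(\eps))\,n_0/N_0$.
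\end{lemma}
{\em Proof:} See Appendix~\ref{app:recursion}.

Applying the lemma to the simulation just constructed proves
Theorem~\ref{thm:achieve}. \hfill $\Box$

\section{Conclusions}

The interactive capacity of a good BSC is set by a tradeoff between
redundancy and the delay in noticing a flip. Without feedback, a
fraction $r$ of redundancy leaves a delay of about $\frac1{2r}$, during
which the conversation makes no progress. Balancing these losses gives
$\sqrt{2\eps}$. To leading order, no scheme with a fixed order of
speaking uses its redundancy better than evenly spaced parity checks
do. Feedback removes the need to pay in advance. Thus the advantage
that \cite{Sahai} found in the error exponent for one-way streams
appears in the capacity itself for conversations.

Some questions remain. For adaptive simulations we have determined the
order of the loss, but its constant only to within a factor of two. For
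fully adversarial errors without hidden shared randomness,
\cite{Haeupler} achieves a loss of order
$\sqrt{\eps\log\log\frac1\eps}$ and conjectures that this too is
optimal. Our converse gives $\Omega(\sqrt\eps)$ there and does not
address the extra factor. Finally, the proof relies on the rate being
near one, and so it does not determine the interactive capacity at any
fixed noise level.

\appendices
\section{Extended Proofs}

\subsection{Lemma~\ref{lem:collisions}} \label{app:collisions}

Let $O_t$ be what Bob hears in round $t$, or a blank if he transmits.
Whether he listens is determined by $(y,O_1^{t-1})$. When both parties
listen, $O_t$ is a fair bit independent of the inputs and the whole
past. Therefore
\begin{align*}
I(x;O_t\mid y,O_1^{t-1})
&\le\PP(\text{Bob listens})-\PP(\text{both listen})\\
&=\PP(\text{only Alice transmits in round }t).
\end{align*}
Given $y$, Alice's $\lceil n/2\rceil$ on-path labels are independent
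fair bits. Bob's output gives each of them with error probability at
most $\eps$. So $I(x;O_1^N\mid y)\ge\lceil n/2\rceil(1-h(\eps))$. The
same argument applies with the parties exchanged and
$\lfloor n/2\rfloor$ labels.

Let $S_1$ be the expected number of rounds with exactly one
transmitter. Adding the two bounds gives $S_1\ge n(1-h(\eps))$. Hence
\[
S\le S_1+2(N-S_1)\le2N-n+nh(\eps).
\]
\hfill $\Diamond$

\subsection{Lemma~\ref{lem:recursion}} \label{app:recursion}

If a party's output disagrees with its own labels, replace it by any
output that agrees with them. This cannot create an error, and it
ensures that equal outputs are correct.

Put $q_i=\eps^{4\cdot2^i}$ and $b_i=\lceil q_i^{-1/4}\rceil$. Suppose
that level $i$ is a scheduled $N_i$-round simulation for an even length
$n_i$, with error probability at most $q_i$. Level $i+1$ makes $b_i+2$
attempts. Each runs level $i$ on the subtree below the current node and
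is followed by an agreement test with $\delta=q_i^3$. A party discards
the attempt if it finds disagreement.

The parties correctly reach depth $n_{i+1}=b_in_i$ unless a test errs or
at least three attempts fail. For small $\eps$, this has probability at
most
\[
(b_i+2)\,q_i^3+\binom{b_i+2}3q_i^3\le q_i^2=q_{i+1}.
\]
Inductively $N_i\ge n_i\ge\eps^{-2-2^i}$, and
\[
\frac{N_{i+1}}{n_{i+1}}\le\frac{N_i}{n_i}\left(1+\frac2{b_i}\right)
\left(1+\frac{O(4^i\log^2\frac1\eps)}{n_i}\right).
\]
Since $b_i\ge\eps^{-2^i}$, the product of all these factors is
$1+O(\eps)$. Thus $N_i/n_i\le(1+O(\eps))N_0/n_0$ for every $i$.

For an arbitrary length $n$ with $n_{i+1}\le n<n_{i+2}$, run
$\lceil n/n_i\rceil\le b_ib_{i+1}$ copies of level $i$ in succession.
This takes at most $(1+1/b_i)\,nN_i/n_i$ rounds. Its error probability
is at most $b_ib_{i+1}q_i\le4q_i^{1/4}$, which tends to zero as
$n\to\infty$. \hfill $\Diamond$

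\end{document}
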